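\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title[Disaggregation of market demand]{Local and global disaggregation of market demand without analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Sonnenschein's problem of describing the total demand of utility maximizing consumers with fixed incomes. Chiappori-Ekeland showed that for real analytic functions, the budget identity is the only local restriction. We prove this for $C^{2,\alpha}$ functions, with the optimal number of consumers. We then treat arbitrary compact sets of prices. If the consumers may also own goods, the budget identity is still the only restriction. If they may not, we show that the revealed preference inequalities characterize the demand of large finite economies, up to an arbitrarily small margin.
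\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the decomposition of a given map $X$, from prices in $P := (0,\infty)^{\ell}$ to bundles of $\ell \geq 2$ goods, as a sum
\begin{equation}\label{Sum}
X(p) = \sum_{i = 1}^n x^i(p).
\end{equation}
Here $x^i(p)$ should maximize an increasing concave utility function under the constraint $p \cdot x \leq m_i$, and the incomes $m_i > 0$ are given constants that add up to $1$. Such a sum is called a market demand. It satisfies the budget identity
\begin{equation}\label{Budget}
p \cdot X(p) = 1.
\end{equation}
If $V^i(p)$ denotes the utility attained by consumer $i$, then (\ref{Sum}) becomes the first-order system
\begin{equation}\label{System}
\sum_{i = 1}^n m_i \frac{DV^i}{p \cdot DV^i} = X,
\end{equation}
to be solved by functions with convex sublevel sets.

When incomes come only from the sale of goods, the theorem of Sonnenschein, Mantel and Debreu says that aggregate excess demand is essentially arbitrary on compact sets of prices (\cite{S1}, \cite{Ma1}, \cite{De}). The case of fixed incomes is more rigid, because the coefficient of $DV^i$ in (\ref{System}) is determined by $V^i$. In 1973 Sonnenschein \cite{S2} asked:
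\begin{equation}\label{Question}
\text{\it Which maps that satisfy the budget identity are market demands?}
\end{equation}
Sonnenschein, Diewert \cite{Di} and Mantel \cite{Ma2} treated the first derivatives of $X$ at a single point, and Andreu \cite{An} treated finite sets of prices. Shafer and Sonnenschein \cite{SS} observed that the nonnegativity of consumption imposes global restrictions. The main positive result is due to Chiappori and Ekeland \cite{CE}, who solved the problem near a point when $n \geq \ell$ and $X$ is real analytic. Their proof rests on the Cartan-K\"ahler theorem, and Ekeland pointed out in \cite{E} that no other way of solving the system was known. To our knowledge, both the local problem for $X \in C^{\infty}$ and the problem on a prescribed region of prices have remained open.

We first solve the local problem for $X \in C^{2,\alpha}$, and in particular for $X \in C^{\infty}$. We then show that $\ell$ consumers suffice on any compact set of prices, provided the $x^i$ may have negative entries (that is, the consumers own goods that they can sell). Finally we consider the global problem with nonnegativity. In that case the values of $X$ at any finite set of prices must lie in an explicit polytope. We prove that when these conditions hold with some margin, $X$ is exactly a market demand on compact sets, for every distribution of income in which no individual share is too large.

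\begin{rem}
The condition $n \geq \ell$ cannot be improved, as is known from \cite{Di}, \cite{Ma2}. If $n < \ell$, take $v \neq 0$ orthogonal to every $x^i(p)$. These bundles are still affordable at the prices $p + sv$, so $p \cdot x^i(p + sv) \geq m_i$. Adding these inequalities gives $sv \cdot X(p + sv) \leq 0$ for small $s$. This fails for $X = p/|p|^2$.
\end{rem}

\begin{rem}
The convex Darboux theorem of Ekeland and Nirenberg (\cite{EN}, see also \cite{B}) gives conditions for a smooth map to be locally a positive combination of gradients of convex functions. It needs no analyticity, but it does not prescribe the coefficients as in (\ref{System}). For economies with fewer consumers than goods see \cite{ED}, and for homothetic preferences see \cite{SU}.
\end{rem}

Section \ref{Statements} contains the precise statements. In Section \ref{LocalProof} we solve (\ref{System}) and prove the first two theorems, and in Section \ref{GlobalProof} we prove the third. A lemma that produces utility functions from solutions of (\ref{System}) is proved in the Appendix.

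\section{Statements of Results}\label{Statements}
By a {\it consumer} we mean a triple $(U,\,m,\,e)$, consisting of an income $m > 0$, an endowment $e \in \overline{P}$, and a utility function $U \in C^2(P)$ such that
$$DU \in P, \qquad D^2U < 0, \qquad U(x) \rightarrow -\infty \text{ as $x$ tends to a point of } \partial P.$$
We call the consumer smooth if $U \in C^{\infty}(P)$. The {\it demand} $x(p)$ is the maximizer of $U(e + x)$ subject to $p \cdot x \leq m$. It exists for each $p \in P$, and it is characterized by
\begin{equation}\label{FOC}
p \cdot x = m, \qquad DU(e + x) \text{ is parallel to } p.
\end{equation}
Smooth consumers have smooth demand, by the implicit function theorem. The classical setting is $e = 0$, in which case $x(p) \in P$.

Throughout the paper $\Omega \subset P$ is open, $\alpha \in (0,1)$, and $X \in C^{2,\alpha}_{loc}(\Omega;\,\R^{\ell})$ satisfies (\ref{Budget}). The incomes $m_1,\,\dots,\,m_n$ are positive and add up to $1$. Our local result is:

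\begin{thm}\label{Local}
Let $n \geq \ell$, and let $\bar{p} \in \Omega$ satisfy $X(\bar{p}) \in P$. Then there are consumers with incomes $m_1,\,\dots,\,m_n$ and zero endowments whose demands add up to $X$ in a neighborhood of $\bar{p}$. If $X$ is smooth, the consumers can be chosen smooth.
\end{thm}

If we allow endowments, the same holds in the large:

\begin{thm}\label{Global}
Let $n \geq \ell$, and let $K \subset \Omega$ be compact. Then there are consumers with incomes $m_1,\,\dots,\,m_n$ and suitable endowments whose demands add up to $X$ on $K$. If $X$ is smooth, the consumers can be chosen smooth.
\end{thm}

The proofs use that (\ref{System}) has only $\ell - 1$ independent equations. With $\ell$ unknowns we may thus impose one more. For the right choice, the linearized system reduces to integration along the rays through the origin. This recovers a derivative in only one direction, so a direct iteration loses regularity. We avoid the loss by adapting the device that G\"unther \cite{Gu} introduced for isometric embeddings. The worst nonlinear term is a gradient plus a more regular remainder, and we absorb the gradient into the extra equation.

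\subsection{Nonnegativity and Revealed Preference}
Fix $p^1,\,\dots,\,p^k \in P$, and consider lists of bundles $x^1,\,\dots,\,x^k \in \overline{P}$ with $p^j \cdot x^j = 1$. We call such a list {\it acyclic} if there are no indices $j_1,\,\dots,\,j_r$ with
$$p^{j_1} \cdot x^{j_2} < 1, \quad p^{j_2} \cdot x^{j_3} < 1, \quad \dots, \quad p^{j_r} \cdot x^{j_1} < 1.$$
Equivalently, the indices can be reordered so that $p^i \cdot x^j \geq 1$ for $i < j$. The set $\mathcal{R}(p^1,\,\dots,\,p^k)$ of acyclic lists is therefore a finite union of compact polytopes.

The choices of a consumer with $m = 1$ and $e = 0$ are acyclic, since $p^i \cdot x^j < 1$ implies $U(x^j) < U(x^i)$. Hence every market demand with zero endowments satisfies
\begin{equation}\label{RP}
(X(p^1),\,\dots,\,X(p^k)) \in \conv \mathcal{R}(p^1,\,\dots,\,p^k) \quad \text{ for all $k$ and all } p^j \in \Omega.
\end{equation}
This uses neither the concavity nor the smoothness of the utilities. Condition (\ref{RP}) is the version for mean demand of the stochastic rationality condition of McFadden and Richter (\cite{MR}, see also \cite{KS}). For example, when $\ell = 2$ it gives $X_2(1/2,\,1) + X_1(1,\,1/2) \leq 5/3$.

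Our last theorem is a converse. Let $X^0(p) := \ell^{-1}(1/p_1,\,\dots,\,1/p_{\ell})$ be the demand that spends equally on all goods.

\begin{thm}\label{Characterization}
The following are equivalent:
\begin{enumerate}
\item[(a)] $X$ satisfies (\ref{RP}).
\item[(b)] For each $\theta \in (0,1)$ and each compact $K \subset \Omega$ there exists $\delta > 0$ with the following property. Whenever $\max_i m_i \leq \delta$, there are consumers with incomes $m_1,\,\dots,\,m_n$ and zero endowments whose demands add up to $(1-\theta)X + \theta X^0$ on $K$.
\end{enumerate}
If $X$ is smooth, the consumers in (b) can be chosen smooth.
\end{thm}

In particular, suppose that (\ref{RP}) holds with a margin, in the sense that it is satisfied by $X + \kappa(X - X^0)$ for some $\kappa > 0$. Taking $\theta = \kappa/(1+\kappa)$, we see that $X$ itself is a market demand with zero endowments on each compact subset of $\Omega$.

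\begin{rem}
Some margin is needed for consumers as defined above, since $X = (1/p_1,\,0,\,\dots,\,0)$ satisfies (\ref{RP}) but is not positive. We do not determine which of the borderline maps are market demands, and our proof gives no explicit bound on $\delta$. We also do not claim that the regularity $C^{2,\alpha}$ is optimal.
\end{rem}

\section{Proof of Theorems \ref{Local} and \ref{Global}}\label{LocalProof}
If $(U,\,1,\,e)$ has demand $x$, then $(U(\cdot/m),\,m,\,me)$ has demand $mx$. We may thus split the consumers into $\ell$ groups, and give the members of each group proportional demands. It therefore suffices to take $n = \ell$ and to write $X = \sum_i m_ix^i$, where the $x^i$ are demands of consumers with unit income.

\subsection{Preliminaries}
We measure prices and income in units of the last good. That is, we use the coordinates
$$z = (q,\,w) := \frac{1}{p_{\ell}}(p_1,\,\dots,\,p_{\ell-1},\,1) \in P, \qquad p = \frac{1}{w}(q,\,1),$$
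where $q \in \R^{\ell - 1}$. We identify sets of prices with their images in these coordinates. We write $D$ for the full gradient, and $\nabla$ for the gradient in the first $\ell - 1$ variables.

To a function $V(z)$ with $V_w > 0$ we associate the bundle given by Roy's identity,
$$x_V := (\xi_V,\, w - q \cdot \xi_V), \qquad \xi_V := -\frac{\nabla V}{V_w}.$$
It satisfies $p \cdot x_V = 1$. If $\Xi$ denotes the first $\ell - 1$ components of $X$, then by (\ref{Budget}) the equation $\sum m_i x_{V^i} = X$ is equivalent to $\sum m_i \xi_{V^i} = \Xi$. The following form of the classical integrability theorem says when $x_V$ is a demand.

\begin{lem}\label{Extension}
Let $B \subset P$ be compact and convex in the coordinates $z$, and let $V$ be $C^2$ near $B$. Assume that at each point of $B$ we have $V_w > 0$, and $D^2V$ is positive definite on the hyperplane orthogonal to $DV$. Let $e \in \overline{P}$ satisfy $e + x_V(B) \subset P$. Then on any compact subset $K$ of the interior of $B$, the map $x_V$ is the demand of a consumer $(U,\,1,\,e)$. If $V$ is smooth, so is $U$.
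\end{lem}

\noindent We prove Lemma \ref{Extension} in the Appendix.

\vspace{2mm}

Next we fix some function spaces. We denote points of $\R^{\ell}$ by $(y,\,t) \in \R^{\ell-1} \times \R$, and the norm of the Banach algebra $C^{2,\alpha} := C^{2,\alpha}(\R^{\ell})$ by $\|\cdot\|$. Let
$$\mathcal{H} := \{h \in C^{2,\alpha} : h_t \in C^{2,\alpha}\}, \qquad \|h\|_{\mathcal{H}} := \|h\| + \|h_t\|.$$
The key point is that a product $\nu \nabla h$, which is only $C^{1,\alpha}$, lies in $\nabla \mathcal{H} + C^{2,\alpha}$:

\begin{lem}\label{Splitting}
There are bounded bilinear maps
$$\Pi : C^{2,\alpha} \times \mathcal{H} \rightarrow \mathcal{H}, \qquad Q : C^{2,\alpha} \times \mathcal{H} \rightarrow (C^{2,\alpha})^{\ell-1}$$
that commute with translations and satisfy
$$\nu \nabla h = \nabla \Pi(\nu,\,h) + Q(\nu,\,h).$$
\end{lem}
\begin{proof}
Let $\Delta$ be the Laplacian in all $\ell$ variables, and let $\Lambda$ be the inverse of $\Delta - 1$ on tempered distributions. It commutes with derivatives and translations, and by Schauder theory it is bounded from $C^{\alpha}(\R^{\ell})$ to $C^{2,\alpha}(\R^{\ell})$ (see \cite{K}). Let a subscript $j$ denote the derivative in $y_j$. In the sense of distributions we have
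$$(\Delta - 1)(\nu h_j) = (\nu \Delta h)_j - \nu_j \Delta h + h_j \Delta \nu + 2D\nu \cdot Dh_j - \nu h_j.$$
The desired identity thus holds with
$$\Pi := \Lambda(\nu \Delta h), \qquad Q^j := \Lambda(-\nu_j\Delta h + h_j \Delta \nu + 2D\nu \cdot Dh_j - \nu h_j).$$
We also have $\Pi_t = \Lambda(\nu_t \Delta h + \nu \Delta h_t)$. In these three formulas the argument of $\Lambda$ involves at most two derivatives of each of $\nu,\,h$ and $h_t$. Its $C^{\alpha}$ norm is therefore bounded by $C\|\nu\|\|h\|_{\mathcal{H}}$.
\end{proof}

\subsection{The Model System}
We now solve the system near a collection of linear functions. It is important that the estimates are uniform in the parameter $\epsilon$ below.

\begin{prop}\label{Model}
Let $a_1,\,\dots,\,a_{\ell} \in \R^{\ell-1}$ be affinely independent, let $m_1,\,\dots,\,m_{\ell} > 0$ add up to $1$, and let $R > 0$. There exist $c_0,\,C_0 > 0$, depending only on $\ell,\,\alpha,\,R$, the $a_i$ and a lower bound for the $m_i$, such that the following holds. If $\epsilon \in [0,1]$ and $f \in (C^{2,\alpha})^{\ell-1}$ satisfies $\|f\| \leq c_0$, then there is $h = (h^1,\,\dots,\,h^{\ell}) \in \mathcal{H}^{\ell}$ with $\|h\|_{\mathcal{H}} \leq C_0\|f\|$ and $|h^i_t| \leq 1/2$ such that
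\begin{equation}\label{ModelEq}
\sum_{i = 1}^{\ell} m_i \frac{a_i + \epsilon \nabla h^i}{1 + h^i_t} = \sum_{i = 1}^{\ell} m_ia_i + f \quad \text{ in } \{|t| < R\}.
\end{equation}
If $f$ is smooth and compactly supported, then $h$ is smooth.
\end{prop}
\begin{proof}
For $h$ small in $\mathcal{H}^{\ell}$ let
$$\nu^i := \frac{1}{1 + h^i_t} - 1, \qquad \text{so that} \qquad \nu^i + h^i_t = \frac{(h^i_t)^2}{1 + h^i_t}.$$
The map $h \mapsto \nu^i \in C^{2,\alpha}$ is given by a convergent power series, so it is smooth. By Lemma \ref{Splitting}, the left side of (\ref{ModelEq}) equals
$$\sum m_ia_i + \epsilon \nabla \sum m_i\left(h^i + \Pi(\nu^i,\,h^i)\right) + \sum m_i\left(a_i\nu^i + \epsilon Q(\nu^i,\,h^i)\right).$$
It thus suffices to solve, in $\{|t| < R\}$, the equations
\begin{equation}\label{Split}
\sum m_ih^i = G(h), \qquad \sum m_ia_ih^i_t = H(h) - f,
\end{equation}
where
$$G(h) := -\sum m_i \Pi(\nu^i,\,h^i), \qquad H(h) := \sum m_i\left(a_i(\nu^i + h^i_t) + \epsilon Q(\nu^i,\,h^i)\right).$$
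The maps $G$ and $H$ are smooth near $0$, with values in $\mathcal{H}$ and $(C^{2,\alpha})^{\ell - 1}$ respectively. They vanish at $0$, and their derivatives at $h$ have norm at most $C\|h\|_{\mathcal{H}}$.

Let $\chi(t)$ be smooth, supported in $(-2R,\,2R)$, and equal to $1$ on $[-R,\,R]$. Define
$$Jg(y,\,t) := \int_{-4R}^{0} (\chi g)(y,\,t+s)\,ds.$$
Then $(Jg)_t = (\chi g)(y,\,t) - (\chi g)(y,\,t-4R)$. Hence $J$ is bounded from $C^{2,\alpha}$ to $\mathcal{H}$, and $(Jg)_t = g$ in $\{|t| < R\}$. By affine independence, the linear map
$$M : \R^{\ell} \rightarrow \R \times \R^{\ell-1}, \qquad Mh := \left(\sum m_ih^i,\, \sum m_ia_ih^i\right)$$
is invertible. Any fixed point of
$$N(h) := M^{-1}\left(G(h),\, J(H(h) - f)\right)$$
solves (\ref{Split}). We have $\|N(0)\|_{\mathcal{H}} \leq C\|f\|$, and the derivative of $N$ has norm at most $1/2$ on the ball $\{\|h\|_{\mathcal{H}} \leq r\}$, for some $r \in (0,1/2)$ independent of $\epsilon$ and $f$. For $c_0$ small, $N$ thus has a unique fixed point $h$ in this ball, and $\|h\|_{\mathcal{H}} \leq 2C\|f\| < r$.

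Finally, assume that $f \in C^{\infty}_c$. We regard $N = N(h;\,f,\,\chi)$ as a smooth function of all three arguments, with $f$ and $\chi$ in $C^{2,\alpha}$. It commutes with the translations $\tau_b g := g(\cdot + b)$. Hence $\tau_bh$ is the unique fixed point of $N(\cdot\,;\,\tau_bf,\,\tau_b\chi)$ in the ball, and it lies in the interior. All derivatives of $f$ and $\chi$ are bounded, so $b \mapsto (\tau_bf,\,\tau_b\chi)$ is smooth with values in $C^{2,\alpha}$. By the implicit function theorem and uniqueness, $b \mapsto \tau_bh$ is smooth with values in $\mathcal{H}^{\ell}$. Evaluating at the origin, we conclude that $h$ is smooth.
\end{proof}

\subsection{Convex Solutions for Large Data}
We use the parameter $\epsilon$ to remove the smallness condition, and a change of variable to gain convexity.

\begin{prop}\label{Convex}
Let $B \subset P$ be a closed box and let $A > 0$. For each $\Xi \in (C^{2,\alpha})^{\ell-1}$ with $\|\Xi\| \leq A$ there are $V^1,\,\dots,\,V^{\ell} \in C^2(P)$ such that
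$$V^i_w > 0, \qquad D^2V^i > 0, \qquad |\xi_{V^i}| \leq C_1, \qquad \sum_{i = 1}^{\ell} m_i\xi_{V^i} = \Xi$$
on $B$. The constant $C_1$ depends only on $A,\,B,\,\alpha$ and the $m_i$. If $\Xi$ is smooth, so are the $V^i$.
\end{prop}
\begin{proof}
Choose affinely independent $a_i$ with $\sum m_ia_i = 0$, a number $R > \max_B|z|^2$, and $\zeta \in C^{\infty}_c(P)$ with $\zeta = 1$ on $B$. The map $z \mapsto (y,\,t) = (q,\,|z|^2)$ is a diffeomorphism of $P$ onto an open set. We may thus define a compactly supported map $F$ on $\R^{\ell}$ by
$$F(q,\,|z|^2) := -2\zeta(z)\,(q + w\,\Xi(z)),$$
and $F := 0$ outside of that open set. We have $\|F\| \leq C(1 + A)$.

For $\epsilon > 0$ small, let $h$ be given by Proposition \ref{Model} with $f = \epsilon F$, and let
$$V^i(z) := a_i \cdot q + \epsilon\left(|z|^2 + h^i(q,\,|z|^2)\right).$$
Then $V^i_w = 2\epsilon w(1 + h^i_t) > 0$, and
\begin{equation}\label{Xi}
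\xi_{V^i} = -\frac{q}{w} - \frac{1}{2\epsilon w}\,\frac{a_i + \epsilon \nabla h^i}{1 + h^i_t}.
\end{equation}
By (\ref{ModelEq}), on $B$ we have
$$\sum m_i\xi_{V^i} = -\frac{q}{w} - \frac{F}{2w} = \Xi.$$
Since $\|h\|_{\mathcal{H}} \leq C(1+A)\epsilon$, we also have $D^2V^i \geq \epsilon\,(2 - C(1+A)\epsilon)I$ on $B$. We now fix $\epsilon$ small, depending only on $A,\,B,\,\alpha$ and the $m_i$. The bound on $\xi_{V^i}$ follows from (\ref{Xi}).
\end{proof}

\subsection{Proofs of the Theorems}

\begin{proof}[{\bf Proof of Theorem \ref{Global}}]
After multiplying by a cutoff function that equals $1$ on $K$, we may assume that $\Xi \in (C^{2,\alpha})^{\ell-1}$. Apply Proposition \ref{Convex} in a box $B \subset P$ that contains $K$ in its interior. Choose $e$ so large that $e + x_{V^i}(B) \subset P$ for all $i$, and apply Lemma \ref{Extension} to each $V^i$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Local}}]
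Let $\bar{z} = (\bar{q},\,\bar{w})$ correspond to $\bar{p}$, and let $\bar{\xi} := \Xi(\bar{z})$. Let $B := [1,3]^{\ell}$, with center $z_0$. For $\tau > 0$ small we define an invertible affine map $\Psi$ by
$$\Psi(z_0 + (q,\,w)) := (\bar{q} + \tau q,\; \bar{w} + \tau\, \bar{\xi} \cdot q + \tau^2 w).$$
The maps $\Xi_{\tau} := \tau^{-1}(\Xi \circ \Psi - \bar{\xi})$ are bounded in $C^{2,\alpha}([0,4]^{\ell})$ as $\tau \rightarrow 0$. We multiply them by a fixed cutoff function, supported in $(0,4)^{\ell}$ and equal to $1$ on $B$, and apply Proposition \ref{Convex}. We obtain functions $V^i$ with $\sum m_i\xi_{V^i} = \Xi_{\tau}$ and $|\xi_{V^i}| \leq C_1$ on $B$, where $C_1$ is independent of $\tau$.

Let $W^i := V^i \circ \Psi^{-1}$. On the convex neighborhood $\Psi(B) \subset \Omega$ of $\bar{z}$ we have $W^i_w > 0$ and $D^2W^i > 0$, and the chain rule gives
$$\xi_{W^i} \circ \Psi = \bar{\xi} + \tau\, \xi_{V^i}.$$
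It follows that $\sum m_i \xi_{W^i} = \Xi$ and $x_{W^i} = X(\bar{p}) + O(\tau)$ on $\Psi(B)$. For $\tau$ small the bundles $x_{W^i}$ thus lie in $P$, and we can apply Lemma \ref{Extension} with $e = 0$.
\end{proof}

\section{Proof of Theorem \ref{Characterization}}\label{GlobalProof}
Let $\mathcal{D}$ be the set of demands of smooth consumers with unit income and zero endowment. Its elements are smooth on $P$ and satisfy $0 < x_j \leq 1/p_j$. We first show that (\ref{RP}) allows us to approximate $X$ by convex combinations of elements of $\mathcal{D}$. We then use $\ell$ further groups of consumers, with total income close to $\theta$, to remove the error.

\subsection{Preliminaries}
The first lemma is a smooth version of Afriat's theorem \cite{A}, due to Chiappori and Rochet \cite{CR}. We include the short proof.

\begin{lem}\label{Afriat}
Assume that $p^j,\,x^j \in P$ satisfy $p^j \cdot x^j = 1$ for $1 \leq j \leq k$, and $p^i \cdot x^j > 1$ for $i < j$. Then some $x \in \mathcal{D}$ satisfies $x(p^j) = x^j$ for all $j$.
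\end{lem}
\begin{proof}
We define affine functions $A_i(x) = u_i + \lambda_i\, p^i \cdot (x - x^i)$ in the order $i = k,\,\dots,\,1$. We first choose $u_i$ so that $u_i < A_j(x^i)$ for all $j > i$, and then $\lambda_i > 0$ so large that $A_i(x^j) > u_j$ for all $j > i$. In this way $A_i(x^i) < A_j(x^i)$ whenever $i \neq j$.

Let $L(x) := \sum_j \log x_j$. For $\eta > 0$ small, the functions $A_i(x) - \eta\, DL(x^i) \cdot (x - x^i)$ are increasing and satisfy the same strict inequalities. Let $G$ be a mollification of their minimum at a sufficiently small scale. Then $U := G + \eta L$ is the utility of a smooth consumer, and $DU(x^i) = \lambda_ip^i$. The result follows from (\ref{FOC}).
\end{proof}

The family $\mathcal{D}$ is not equicontinuous, so it is not obvious that finitely many values of a demand say anything about its integrals. The next lemma is a substitute for equicontinuity. It is related to the almost everywhere uniqueness of demand (see \cite{MN}).

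\begin{lem}\label{AE}
Let $S \subset P$ be compact, let $x^{(k)} \in \mathcal{D}$, and let $\pi_k : S \rightarrow P$ converge uniformly to the identity. Then along a subsequence,
$$x^{(k)}(\pi_k(p)) - x^{(k)}(p) \rightarrow 0 \quad \text{ for almost every } p \in S.$$
\end{lem}
\begin{proof}
The graphs of the $x^{(k)}$ over a compact neighborhood of $S$ in $P$ are uniformly bounded. Along a subsequence they converge in the Hausdorff distance to a compact set $\Gamma$. Let $\Gamma(p)$ be the fiber over $p$. It contains all limit points of the two sequences in the statement, so it suffices to show that $\Gamma(p)$ is a single point for almost every $p \in S$.

Points $(p,\,x) \in \Gamma$ satisfy $p \cdot x = 1$. Since the choices made by each $x^{(k)}$ are acyclic, no two points $(p,\,x),\,(p',\,x') \in \Gamma$ satisfy
\begin{equation}\label{Cycle}
p' \cdot x < 1 \quad \text{ and } \quad p \cdot x' < 1.
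\end{equation}
For $v \in \mathbb{Q}^{\ell} \backslash \{0\}$, let $E_v$ be the set of $p$ such that $v \cdot x$ takes both positive and negative values on $\Gamma(p)$. This is a countable union of compact sets. Suppose that $p$ and $p' = p + sv$ both lie in $E_v$, with $s > 0$. Choosing $x \in \Gamma(p)$ with $v \cdot x < 0$ and $x' \in \Gamma(p')$ with $v \cdot x' > 0$, we get (\ref{Cycle}), a contradiction. Thus $E_v$ meets each line parallel to $v$ at most once, and it has measure zero.

Two distinct points of $\Gamma(p)$ are linearly independent, because both satisfy $p \cdot x = 1$. Hence every $p$ with more than one point in its fiber lies in some $E_v$.
\end{proof}

\subsection{Approximation}

\begin{lem}\label{Weak}
If $X$ satisfies (\ref{RP}) and $S \subset \Omega$ is compact, then $X$ lies in the closure of $\conv \mathcal{D}$ in $L^2(S;\,\R^{\ell})$.
\end{lem}
\begin{proof}
By the Hahn-Banach theorem it suffices to show, for each $\psi \in L^2(S;\,\R^{\ell})$, that
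\begin{equation}\label{Dual}
\int_S \psi \cdot X\,dp \leq \sup_{x \in \mathcal{D}} \int_S \psi \cdot x\,dp.
\end{equation}
Given $k$, divide $S$ into finitely many nonempty Borel sets $S_j$ of diameter at most $1/k$. Choose $p^j \in S_j$, and let $\psi^j := \int_{S_j}\psi\,dp$. By (\ref{RP}) and the continuity of $X$, there is an acyclic list $(x^j)$ such that
$$\sum_j \psi^j \cdot x^j \geq \sum_j \psi^j \cdot X(p^j) = \int_S \psi \cdot X\,dp + o(1)$$
as $k \rightarrow \infty$.

Order the indices so that $p^i \cdot x^j \geq 1$ for $i < j$. Take a strictly increasing sequence of numbers $\lambda_j$ close to $1$, and replace $(p^j,\,x^j)$ by $(p^j/\lambda_j,\,\lambda_jx^j)$. This makes the inequalities strict. We then move each bundle slightly within its budget plane, so that it lies in $P$. The resulting data $(\tilde{p}^j,\,\tilde{x}^j)$ satisfy the hypotheses of Lemma \ref{Afriat}, and we can arrange that they are within $1/k$ of the original data.

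Let $x^{(k)} \in \mathcal{D}$ satisfy $x^{(k)}(\tilde{p}^j) = \tilde{x}^j$, and let $\pi_k := \tilde{p}^j$ on $S_j$. Then
$$\int_S \psi \cdot (x^{(k)} \circ \pi_k)\,dp \geq \int_S \psi \cdot X\,dp + o(1).$$
Inequality (\ref{Dual}) follows from Lemma \ref{AE} and dominated convergence.
\end{proof}

To improve the convergence we average over changes in the units of the goods, a device used for example by Grandmont \cite{Gr}.

\begin{prop}\label{Strong}
Assume that $X$ satisfies (\ref{RP}). Let $\zeta \in C^{\infty}_c(\Omega)$, $\beta \in (0,\alpha)$ and $\eta > 0$. Then there exists $Y \in \conv \mathcal{D}$ such that $\|\zeta(X - Y)\|_{C^{2,\beta}} < \eta$.
\end{prop}
\begin{proof}
We describe a map $x(p)$ by its budget shares as functions of the logarithms of the prices:
$$\hat{x}_j(s) := p_jx_j(p), \qquad p = (\exp s_1,\,\dots,\,\exp s_{\ell}).$$
Replacing $U(x)$ by $U(x_1\exp(-b_1),\,\dots,\,x_{\ell}\exp(-b_{\ell}))$ replaces $\hat{x}$ by $\hat{x}(\cdot + b)$. The set $\hat{\mathcal{D}} := \{\hat{x} : x \in \mathcal{D}\}$ is thus invariant under translations.

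Let $S \subset \Omega$ be a compact neighborhood of the support of $\zeta$. The $C^{2,\beta}$ and $C^3$ norms below are taken in a smaller neighborhood. First fix a nonnegative mollifier $\rho$, with support so small that $\rho \ast \hat{X}$ is close to $\hat{X}$ in $C^{2,\beta}$. By Lemma \ref{Weak}, we can find $Y' \in \conv \mathcal{D}$ so close to $X$ in $L^2(S)$ that $\rho \ast \hat{Y}'$ is close to $\rho \ast \hat{X}$ in $C^3$. Finally, since $\hat{Y}'$ is smooth, Riemann sums approximate $\rho \ast \hat{Y}'$ in $C^3$ by finite convex combinations of translates of $\hat{Y}'$. These lie in $\conv \hat{\mathcal{D}}$.
\end{proof}

\subsection{Proof of Theorem \ref{Characterization}}
\begin{proof}
Assume (b). Taking $K$ finite, we see that $(1-\theta)X + \theta X^0$ satisfies (\ref{RP}). The polytopes in (\ref{RP}) are closed, so (a) follows by letting $\theta \rightarrow 0$.

Now assume (a), and fix $\theta$ and $K$. Let $B \subset P$ be a closed box in the coordinates $z$ that contains $K$ in its interior. Let $\zeta \in C^{\infty}_c(\Omega)$ equal $1$ on $K$, and let $\beta := \alpha/2$.

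\vspace{2mm}

{\bf Correcting Small Errors.} For $1 \leq i \leq \ell$ define the Cobb-Douglas demands $c^i$ by
$$c^i_j(p) := \frac{s^i_j}{p_j}, \qquad s^i_j := \frac{1}{2}\delta_{ij} + \frac{1}{2\ell}.$$
Their average is $X^0$. We claim that there exists $\eta > 0$ with the following property. Suppose that
\begin{equation}\label{Small}
\left|\theta_i - \frac{\theta}{\ell}\right| \leq \frac{\theta}{2\ell} \ \text{ for all } i, \qquad p \cdot Z = 0, \qquad \|\zeta Z\|_{C^{2,\beta}} \leq 2\eta.
\end{equation}
Then there are consumers with unit income and zero endowment, smooth if $Z$ is, whose demands $x^1,\,\dots,\,x^{\ell}$ satisfy
\begin{equation}\label{Correction}
\sum_{i = 1}^{\ell} \theta_i(x^i - c^i) = Z \quad \text{ on } K.
\end{equation}

To see this we use the variables $y_j = \log q_j$ and $t = \log w$, and we take $R$ so large that $|t| < R$ on $B$. The vectors $a_i := -(s^i_1,\,\dots,\,s^i_{\ell-1})$ are affinely independent. Consider
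$$V^i := t + a_i \cdot y + h^i(y,\,t).$$
Since $p_j = q_j/w$, the first $\ell - 1$ budget shares of $x_{V^i}$ are the components of
$$-\frac{a_i + \nabla h^i}{1 + h^i_t}.$$
When $h = 0$ we have $x_{V^i} = c^i$, and the hypotheses of Lemma \ref{Extension} hold with $e = 0$. Indeed, if $(\dot{q},\,\dot{w}) \neq 0$ is orthogonal to $DV^i$ and $v_j := \dot{q}_j/q_j$, then $\dot{w}/w = \sum_{j < \ell} s^i_jv_j$. By the Cauchy-Schwarz inequality, the second derivative of $V^i(z)$ in this direction is
$$\sum_{j < \ell} s^i_jv_j^2 - \Big(\sum_{j < \ell} s^i_jv_j\Big)^2 \geq s^i_{\ell}\sum_{j < \ell} s^i_jv_j^2 > 0.$$
Since $B$ is compact, these hypotheses persist when $h$ is small in $C^2$.

Let $\bar{\theta} := \sum \theta_i \in [\theta/2,\,3\theta/2]$. We apply Proposition \ref{Model} with exponent $\beta$, with $\epsilon = 1$, with the weights $\theta_i/\bar{\theta} \geq 1/(3\ell)$, and with
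$$f_j := -\bar{\theta}^{-1}\zeta\, p_jZ_j, \qquad j < \ell.$$
For $\eta$ small this is allowed, and the solution $h$ is so small that Lemma \ref{Extension} applies to each $V^i$. Equation (\ref{ModelEq}) gives the first $\ell - 1$ components of (\ref{Correction}). The last component follows because both sides are orthogonal to $p$. This proves the claim.

\vspace{2mm}

{\bf Distributing the Income.} By Proposition \ref{Strong} there is a convex combination $Y = \sum_{k = 1}^N \lambda_k Y^k$ of demands $Y^k \in \mathcal{D}$ such that $\|\zeta(X - Y)\|_{C^{2,\beta}} < \eta$.

Assume that $\max_i m_i \leq \delta$. We can then divide the consumers into $N + \ell$ consecutive groups, whose total incomes $\mu_1,\,\dots,\,\mu_N,\,\theta_1,\,\dots,\,\theta_{\ell}$ satisfy
$$|\mu_k - (1-\theta)\lambda_k| \leq \delta, \qquad |\theta_i - \theta/\ell| \leq \delta.$$
(End each group as soon as the cumulative income reaches the cumulative target.) Let
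\begin{align*}
Z &:= (1-\theta)X + \theta X^0 - \sum_k \mu_kY^k - \sum_i \theta_ic^i \\
&= (1-\theta)(X - Y) + \sum_k \left((1-\theta)\lambda_k - \mu_k\right)Y^k + \sum_i \left(\theta/\ell - \theta_i\right)c^i.
\end{align*}
The first line shows that $p \cdot Z = 0$. The second shows that the remaining conditions in (\ref{Small}) hold for $\delta$ small, depending on $Y$ but not on the individual incomes. Let the $x^i$ be as in (\ref{Correction}). We give a consumer of income $m$ the demand $mY^k$ if he belongs to the $k$-th of the first $N$ groups, and $mx^i$ if he belongs to the $i$-th of the last $\ell$ groups. The total demand on $K$ is
$$\sum_k \mu_kY^k + \sum_i \theta_ix^i = (1-\theta)X + \theta X^0.$$
If $X$ is smooth then so is $Z$, and all of the consumers are smooth.
\end{proof}

\section{Appendix}
Here we prove Lemma \ref{Extension}. We first define a utility on the image of $x_V$ that separates quadratically from its tangent planes. We then extend, mollify and glue. This is a common way to build convex functions from prescribed data; see e.g. \cite[Section 5.2]{Mo}.

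\subsection{Separation from Tangent Planes}
Replacing $V$ by $\exp(kV)$ does not change $x_V$. Taking $k$ large, we may thus assume that $D^2V \geq 2cI$ on $B$ for some $c > 0$. For $z,\,z' \in B$ we write
$$x = x_V(z), \quad x' = x_V(z'), \quad r = |z' - z|, \quad s = V(z') - V(z), \quad \rho = \frac{V_w(z)}{V_w(z')}.$$
Then $\rho \geq \rho_0$ and $|\rho - 1| \leq Cr$ for some fixed $\rho_0,\,C > 0$. By the definition of $x_V$ and the convexity of $V$ and $B$,
\begin{equation}\label{Cost}
V_w(z)\,(q,\,1) \cdot (x' - x) = \rho\, DV(z') \cdot (z' - z) \geq \rho s + c\rho_0r^2.
\end{equation}
We claim that for $\kappa$ large, independent of $z$ and $z'$, we have
\begin{equation}\label{Concavify}
\frac{1 - \exp(-\kappa s)}{\kappa} \leq \rho s + \frac{c\rho_0}{2}r^2.
\end{equation}
If $\kappa s \geq 1/\rho_0$, then the left side is at most $1/\kappa \leq \rho s$. Otherwise, by Taylor's formula it is at most $s - \frac{\kappa}{2}\exp(-1/\rho_0)s^2$. Since
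$$s \leq \rho s + Cr|s| \leq \rho s + \frac{c\rho_0}{2}r^2 + C's^2,$$
the claim follows.

Let $u := -\kappa^{-1}\exp(-\kappa V)$, and let $g(z) := u_w(z)\,(q,\,1)$. The vector $g(z)$ is a positive multiple of $p$. Combining (\ref{Cost}) and (\ref{Concavify}) and multiplying by $\exp(-\kappa V(z))$, we obtain
\begin{equation}\label{Separation}
u(z') \leq u(z) + g(z) \cdot (x' - x) - \gamma r^2
\end{equation}
for some fixed $\gamma > 0$.

Adding (\ref{Separation}) to the same inequality with $z$ and $z'$ exchanged gives
$$2\gamma r^2 \leq (g(z) - g(z')) \cdot (x' - x) \leq Cr|x' - x|.$$
The $C^1$ map $x_V$ is therefore bi-Lipschitz on $B$, and it is a diffeomorphism from the interior of $B$ onto an open set $\mathcal{O}$. Define $U_0 := u \circ x_V^{-1}$ on $x_V(B)$. By (\ref{Separation}) we have $DU_0 = g \circ x_V^{-1}$ in $\mathcal{O}$. In particular $U_0 \in C^2(\mathcal{O})$, and $U_0$ is smooth there if $V$ is smooth.

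\subsection{Global Extension}
Let $L(x) := \sum_j \log(e_j + x_j)$. Its first and second derivatives are bounded on the convex hull of $x_V(B)$. Hence, for $\eta > 0$ small, the affine functions
$$A_z(b) := u(z) - \eta L(x) + \left(g(z) - \eta\, DL(x)\right) \cdot (b - x), \qquad x = x_V(z),$$
are increasing in $b \in \R^{\ell}$, and by (\ref{Separation}) they lie above $U_0 - \eta L$ on $x_V(B)$. It follows that $G := \min_{z \in B} A_z$ is concave and increasing on $\R^{\ell}$, and that $G = U_0 - \eta L$ on $x_V(B)$.

Let $G_{\sigma}$ be the mollification of $G$ at scale $\sigma$, and let $\varphi \in C^{\infty}_c(\mathcal{O})$ equal $1$ near $x_V(K)$. We define $U$ on $P$ by
$$U(e + \cdot) := G_{\sigma} + \eta L + \varphi\,(G - G_{\sigma}).$$
The first term is smooth, concave and increasing on $\R^{\ell}$. The second has positive partial derivatives and negative definite Hessian, and it tends to $-\infty$ at the boundary. The third is supported in a fixed compact set, and it tends to $0$ in $C^2$ as $\sigma \rightarrow 0$ because $G \in C^2(\mathcal{O})$. Thus $(U,\,1,\,e)$ is a consumer for $\sigma$ small, and it is smooth if $V$ is.

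Near $x_V(K)$ we have $U(e + \cdot) = U_0$. For $z \in K$ the gradient $DU(e + x_V(z)) = g(z)$ is therefore parallel to $p$, and by (\ref{FOC}) the demand is $x_V(z)$. This proves Lemma \ref{Extension}.

\end{document}
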